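\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\defn}[1]{\emph{\textbf{#1}}}

\title{The Exact Space Complexity of Dynamic Retrieval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dynamic retrieval data structure maintains a function $f:S\to[2^b]$ on a changing set $S$ of at most $n$ keys from $[U]$, and may answer arbitrarily on other keys. For $n^3\le U\le n^{O(1)}$, its optimal space is known to be $nb+\Theta(n\log\log n)$ bits, but even the leading constant of the redundancy has been unknown. We determine the optimal space up to $o(n)$ bits. For every $b\ge1$ and $\omega(n)\le U\le 2^{n^{1/3}}$, it is
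\[
nb+n\log\log\frac Un+n\log(1-2^{-b})+n\log\frac{e^2\ln2}{2}\pm o(n).
\]
This is a special case of an exact formula for dynamic Bloomier filters, which also accounts for false positives and for a small probability of error. The same method determines the space of dynamic filters to within a factor of $1.13$ for every constant false-positive rate. At rate $1/2$, it raises the lower bound from about $1.1n$ bits to $1.97n$ bits. Finally, we give one short argument that proves the known $n\log e$ redundancy bounds for both value-dynamic retrieval and dynamic filters, answering a question of Hu, Kuszmaul, Liang, and Zhou. The lower bounds make no assumption about running time or history independence.
\end{abstract}

\section{Introduction}

Many systems attach a short value to each member of a changing collection of objects, and only ever look up objects that they know to be present. A server may keep a few status bits for each open connection, for instance. Most of the space of a hash table would then go to the keys, which the application does not need to get back. How much must a data structure remember about its keys, just to keep their values apart as keys come and go? In this paper, we answer this question up to $o(1)$ bits per key.

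Formally, in the \emph{dynamic retrieval problem}, a data structure maintains a set $S\subseteq[U]$ of at most $n$ keys and a function $f:S\to[2^b]$ under three operations:
\begin{itemize}
\item \textsc{Insert}: Given $x\notin S$ and $v\in[2^b]$, add $x$ to $S$ with $f(x)=v$.
\item \textsc{Delete}: Given $x\in S$, remove $x$ from $S$.
\item \textsc{Query}: Given $x\in S$, return $f(x)$.
\end{itemize}
The space used beyond $nb$ bits is called the \emph{redundancy}. Sharp bounds are known for two restrictions of the problem. If neither $S$ nor $f$ changes, the redundancy is $o(n)$ \cite{DP08,Por09}. If only $f$ changes (\emph{value-dynamic} retrieval) and $b=\omega(1)$, it is $n\log e\pm o(n)$, by minimal perfect hashing \cite{HT01} and a recent lower bound of Hu, Kuszmaul, Liang, and Zhou \cite{HKLZ26}.

The full problem is less well understood. The standard solution stores a short fingerprint of each key, and stores a new key explicitly when its fingerprint is already taken. This gives redundancy $O(n\log\log(U/n))$ \cite{MPP05,DMPP06}. Following \cite{CKRT04,MPP05}, Kuszmaul, Putterman, Xu, Zhou, and Zhou \cite{KPX25} proved that redundancy $\Omega(n\log\log n)$ is necessary for all $b$ when $U\ge n^3$. These bounds are an unbounded number of bits per key apart.

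\paragraph{The exact redundancy of dynamic retrieval.}
We prove that, for every $b\ge1$ and $\omega(n)\le U\le2^{n^{1/3}}$, the optimal expected space is
\begin{equation}
nb+n\log\log\frac Un+n\log(1-2^{-b})+n\log\frac{e^2\ln2}{2}\pm o(n)
\label{eq:retrieval}
\end{equation}
bits. The last constant is $1.356\ldots$\,. In particular, the formula is exact even for one-bit values.

We obtain \eqref{eq:retrieval} from a more general result. A \emph{dynamic Bloomier filter} must, in addition, answer $\bot$ on each key outside of $S$ with probability at least $1-\eps$. We also allow each query to a key in $S$ to be wrong with a small probability $\delta$. With $K=\min\{U/n,1/\delta\}$, and under mild conditions on the parameters, the optimal space is
\begin{equation}
nb+n\cdot\min_{0<\lambda\le\eps}\left\{\log\frac e\lambda+\frac\lambda2\,(1-2^{-b})\log K\right\}\pm o(n)
\label{eq:main}
\end{equation}
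bits (Theorem~\ref{thm:main}). The first term in the minimum pays for fingerprints from a range of size $n/\lambda$. The second pays $\log K$ bits for each pair of keys with equal fingerprints and different values. Setting $\eps=1$ and $\delta=0$ gives \eqref{eq:retrieval}. Setting $b=0$ gives the bound $n\log\eps^{-1}+n\log e\pm o(n)$ of Kuszmaul, Liang, and Zhou \cite{KLZ25} for dynamic filters with $\eps=o(1)$.

\paragraph{Filters with constant false-positive rates.}
For constant $\eps$, the space of dynamic filters has been far from determined. At $\eps=1/2$, the lower bounds of \cite{LP13,CSY26} are about $1.1n$ bits, while known constructions use more than $2n$ bits. We prove a lower bound of
\[
n\log\frac{e}{\ln(1/(1-\eps))}-o(n)
\]
bits for every constant $\eps\le1-1/e$, and a companion bound for larger $\eps$ (Theorem~\ref{thm:constant}). Fingerprinting comes within a factor of $1.13$ of these bounds for all $\eps$. At $\eps=1/2$, the optimum lies between $1.97n$ and $2.22n$ bits. At $\eps=2^{-8}$, it is determined to within $0.002$ bits per key. We do not close the remaining gap.

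\paragraph{One proof for both $n\log e$ bounds.}
Hu et al.\ \cite{HKLZ26} ask whether a single approach can yield both their lower bound and that of \cite{KLZ25}. We give such an approach (Theorem~\ref{thm:warm-up}). It also shows that both bounds survive a small probability of error, and that both hold for data structures that are built offline and then modified only $\alpha n$ times, for any constant $\alpha>0$.

\paragraph{High-level approach.}
Our main lower bounds use a sliding window: each step deletes the oldest key and inserts a random new key with a random value. The chain rule splits the memory into one term per stored key $x$, namely the information that the memory holds about $x$ given all older keys. Now, an observer who knows the older keys knows every deletion that precedes that of $x$. The observer can therefore run the data structure forward through the rest of the life of $x$. The data structure must preserve the answer of every key that might plausibly be $x$ for this whole time.

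This forces a tradeoff. If each insertion makes few keys plausible, then the memory says a lot about which key was inserted. If it makes many keys plausible, then later insertions often land on a plausible key and contradict its answer. Such a key has to be singled out from all the others, which costs about $\log K$ bits. Since the workload looks the same at all times, both costs are governed by one nondecreasing sequence, which records how many keys are made plausible by windows of each length. An elementary inequality for this sequence gives \eqref{eq:main}, and a second one gives the bound for constant $\eps$.

\paragraph{Paper outline.}
Section~\ref{sec:prelim} gives the definitions. Section~\ref{sec:warm-up}, which can be read on its own, proves the two $n\log e$ bounds. Section~\ref{sec:window} develops the sliding-window tools. We apply them to retrieval and Bloomier filters in Section~\ref{sec:main}, and to constant false-positive rates in Section~\ref{sec:constant}. The upper bounds are in Appendix~\ref{sec:upper}. They assume free random hash functions and ignore running time.

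\subsection{Related Work}

\paragraph{Dynamic retrieval.}
Bloomier filters were introduced by Chazelle, Kilian, Rubinfeld, and Tal \cite{CKRT04}. Mortensen, Pagh, and P\v{a}tra\c{s}cu \cite{MPP05} obtained the bound $\Theta(nb+n\log\log(U/n))$, and Demaine et al.\ \cite{DMPP06} achieved redundancy $O(n\log\log(U/n))$ with constant-time operations. The lower-bound proof in \cite{KPX25} gives redundancy about $\frac12n\log\log n$. Resizable versions of the problem are studied in \cite{KPX26}. The idea that a new key is expensive when it could be mistaken for an old one comes from \cite{CKRT04,MPP05,KPX25}, and our upper bound is a tuned version of the standard fingerprint scheme.

\paragraph{Value-dynamic retrieval.}
Kuszmaul and Walzer \cite{KW24} proved that the redundancy is $\Omega(n)$, and Hu et al.\ \cite{HKLZ26} found the constant for $b=\omega(1)$. Our warm-up is built on an idea of \cite{HKLZ26}: a batch of updates that destroys too few other values could be used as extra storage. We apply this idea to a second sample from the posterior distribution, which removes the need for illegal operations and makes it work for filters too.

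\paragraph{Filters.}
Fingerprinting and the static bound $n\log\eps^{-1}$ are due to Carter et al.\ \cite{CFG78}. Separations between static and dynamic filters appear in \cite{LP13,KW24,CSY26}, and constant-time fingerprint filters in \cite{BFK22,BHK26}. Locating a key in the difference of two nested accepted sets is an idea from \cite{LP13,PSW13,KLZ25}. One half of our Lemma~\ref{lem:averaging} plays the role of the main numerical lemma of \cite{KLZ25}. Chen, Shen, and Yu \cite{CSY26} use a chain rule to control whether a continuation is legal for other possible key sets, and our Lemma~\ref{lem:persist} deals with that issue in a similar spirit. Sliding windows were studied by Naor and Yogev \cite{NY15}, in a harder model where the filter is not told which key expires.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Notation.}
We write $[m]=\{1,\dots,m\}$, and use $\log$ for base $2$ and $\ln$ for base $e$. Space is measured in bits, while entropy and mutual information are measured in nats. For $A\subseteq[U]$, let $\mu(A)=|A|/U$. All parameters may depend on $n$, and $n$ is always sufficiently large.

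\paragraph{Problem definitions.}
\begin{definition}[Dynamic Bloomier Filter]
Let $n\le U$ and $b\ge0$ be integers, let $\eps\in(0,1]$, and let $\delta\in[0,1)$. A dynamic Bloomier filter starts from $S=\varnothing$ and supports \textsc{Insert}, \textsc{Delete}, and \textsc{Query}, where a query may be made to any $x\in[U]$ and returns an element of $[2^b]\cup\{\bot\}$. A sequence of operations is \defn{legal} if it inserts only absent keys, deletes only present keys, and keeps $|S|\le n$. After every fixed legal sequence, and for every fixed $x$:
\begin{itemize}
\item if $x\in S$, then $\textsc{Query}(x)=f(x)$ with probability at least $1-\delta$;
\item if $x\notin S$, then $\textsc{Query}(x)=\bot$ with probability at least $1-\eps$.
\end{itemize}
\end{definition}

A key is \defn{accepted} if its answer is not $\bot$. \defn{Dynamic retrieval} is the case $\eps=1$, and a \defn{dynamic filter} is the case $b=0$. In \defn{value-dynamic retrieval}, the data structure is built from $S$ and $f$, and the only modification is to change the value of a key in $S$.

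\paragraph{Computational model.}
The data structure has free access to a read-only random tape $R$. Each operation is a function of its arguments, the tape, and the current \defn{memory configuration}, and queries leave the configuration unchanged. For each tape, the configurations form a prefix-free set of bit strings, as they do for a memory of fixed size. The data structure \defn{uses $M$ bits} if, after every fixed legal sequence, the expected length of its configuration is at most $M$.

\paragraph{Entropy arguments.}
We use three standard facts (see \cite{CT06}). The first is the source coding bound.

\begin{fact}
\label{fact:source}
If $\sigma$ is the configuration after a random legal sequence that is independent of $R$, then $H(\sigma\mid R)\le M\ln2$.
\end{fact}

\begin{fact}
\label{fact:variational}
Let $\tilde X$ have the same conditional law as $X$ given $W$, and be conditionally independent of $Y$ given $W$. For every positive function $g$,
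\[
I(X;Y\mid W)\ge1+\E[\ln g(X,Y,W)]-\E[g(\tilde X,Y,W)].
\]
\end{fact}

This follows by applying the elementary inequality
\begin{equation}
\Lambda\ln(eg/\Lambda)\le g\qquad(\Lambda\ge0,\ g>0)
\label{eq:elementary}
\end{equation}
to the likelihood ratio $\Lambda$ between the laws of $(X,Y,W)$ and $(\tilde X,Y,W)$. The last fact is Fano's inequality for lists, in which $h_2$ is the binary entropy function.

\begin{fact}
\label{fact:fano}
Let $X$ take values in a set of size $N$, and let $A$ be a subset determined by $W$, with $\E|A|\le\beta N$. If $\Pr[X\notin A]=p$, then $H(X\mid W)\le\ln N-(1-p)\ln(1/\beta)+h_2(p)$.
\end{fact}

\section{Warm-Up: One Lower Bound for Filters and Value-Dynamic Retrieval}
\label{sec:warm-up}

\begin{theorem}
\label{thm:warm-up}
Let $\alpha>0$ be a constant. Consider a data structure that is built offline from $n$ keys, and that must then support at most $\alpha n$ modifications, with error probability $\delta$ per query.
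\begin{enumerate}
\item[(a)] If it solves value-dynamic retrieval with $b=\omega(1)$, $U=\omega(n)$, and $\delta b=o(1)$, then it uses at least $nb+n\log e-o(n)$ bits.
\item[(b)] If it is a filter with $\eps=o(1)$, $U=\omega(n/\eps)$, and $\delta\log\eps^{-1}=o(1)$, then it uses at least $n\log\eps^{-1}+n\log e-o(n)$ bits.
\end{enumerate}
\end{theorem}

\paragraph{Intuition.}
Given the memory, sample a second data set that could have produced it, and call its elements \emph{ghosts}. Now replace $s$ real elements by fresh ones. The memory has room for only about $n$ elements, so it must stop accepting about $s$ ghosts. It does not, however, stop accepting the other real elements. Revealing $s$ real elements therefore rules out a definite fraction of the candidates for the rest, and these savings add up to $n\log e$ bits.

\paragraph{A more general statement.}
Let $X$ and $V$ be finite sets, and call the elements of $X\times V$ \defn{items}. Fix a constant integer $B\ge2$, and let $s=\lfloor n/B\rfloor$. An \defn{instance} consists of $n$ items $y_i=(x_i,v_i)$ and a tuple $F=(v_1',\dots,v_s')\in V^s$. We are given a family of legal instances that is closed under permuting $y_1,\dots,y_n$ and contains an $e^{-o(n)}$ fraction of all instances.

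A \defn{list structure} builds a configuration $\sigma$ from the unordered collection of the $n$ items. It then receives $F$ and an ordered batch of $s$ of these items. From these and $\sigma$, it computes a configuration $\tau$ that stores the same collection, except that the $r$-th item of the batch has its second coordinate replaced by $v_r'$. Together with the tape, each configuration determines a set of accepted items. For every fixed legal instance and batch, both $\sigma$ and $\tau$ must have expected length at most $M$ and satisfy the following:
\begin{itemize}
\item each stored item is accepted with probability at least $1-\delta$;
\item for each $x\in X$, the expected number of $v\in V$ such that $(x,v)$ is accepted is at most $\eps|V|$.
\end{itemize}

\begin{proposition}
\label{prop:list}
If $\eps=o(1)$ and $\delta\log\eps^{-1}=o(1)$, then every list structure has
\[
M\ge n\log\eps^{-1}+\left(1-O\left(\frac{\log B}{B}\right)\right)n\log e-o(n).
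\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:warm-up}]
For (a), take $X=[U]$, $V=[2^b]$, and $\eps=2^{-b}$. An instance is legal if the $x_i$ are distinct, and $(x,v)$ is accepted if $\textsc{Query}(x)=v$. For (b), take $|X|=1$ and $V=[U]$, and replace $\eps$ by $\eps+n/U=(1+o(1))\eps$. An instance is legal if its $n+s$ keys are distinct. In both cases, an $e^{-O(n^2/U)}$ fraction of the instances is legal, and at most $2s$ modifications are used. Apply Proposition~\ref{prop:list} with an arbitrarily large constant $B\ge2/\alpha$.
\end{proof}

The rest of the section proves Proposition~\ref{prop:list}. Let $N=|X||V|$ and $\ell=\ln(1/\eps)$. We may assume that $M\ln2\le n\ell+n$.

\paragraph{Definitions.}
Draw a uniformly random legal instance $(y,F)$. For $0\le k<n$, let
\[
W_k=(R,\sigma,F,y_1,\dots,y_k),\qquad E_k=\ln N-H(y_n\mid W_k).
\]
The sequence $E_k$ is nondecreasing. The items $y_{k+1},\dots,y_n$ are exchangeable given $W_k$, so we also have $E_k=\ln N-H(y_{k+1}\mid W_k)$. Since $H(y\mid F)\ge n\ln N-o(n)$, the chain rule and Facts~\ref{fact:source} and~\ref{fact:fano} give
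\begin{equation}
\sum_{k=0}^{n-1}E_k\le M\ln2+o(n),\qquad E_0\ge\ell-o(1).
\label{eq:warm-sum}
\end{equation}
Fix $k\le n-2s$, and let $\tau$ be the configuration obtained from the batch $y_{k+1},\dots,y_{k+s}$. Let $\tilde y$ be a conditionally independent copy of $y$ given $W_k$, so that $\tilde y_i=y_i$ for $i\le k$. Let $p$ be the probability that $\tau$ rejects $\tilde y_i$, which is the same for all $i>k$.

\begin{claim}
\label{clm:ghosts}
We have $p(n-k)\ge s-o(n)$.
\end{claim}

\begin{proof}
By \eqref{eq:warm-sum}, any $s$ of the terms $E_i$ sum to at most $s\ell+O(n)$. Hence the batch has entropy at least $s\ln N-s\ell-O(n)$ given $W_k$. By Fact~\ref{fact:fano}, we have $H(v_i\mid R,\sigma,x_i)\le\ln|V|-\ell+o(1)$ for each $i$. Subtracting,
\[
H(x_{k+1},\dots,x_{k+s}\mid W_k)\ge s\ln|X|-O(n).
\]
Let $Z$ be the sequence of $n+s$ items $\tilde y_1,\dots,\tilde y_n,(x_{k+1},v_1'),\dots,(x_{k+s},v_s')$. The triple $(R,\tilde y,F)$ is distributed as $(R,y,F)$, and $\tilde y$ is independent of the batch given $W_k$. Therefore
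\[
H(Z\mid R)\ge H(y,F)+H(x_{k+1},\dots,x_{k+s}\mid W_k)\ge(n+s)\ln N-O(n).
\]
On the other hand, $\tau$ accepts at most $\eps N$ items in expectation. It rejects each of $n-k$ items of $Z$ with probability $p$, and each of the others with probability at most $\delta$. Applying Fact~\ref{fact:fano} to each item,
\[
H(Z\mid R)\le H(\tau\mid R)+H(Z\mid R,\tau)\le n\ell+(n+s)\ln N-\bigl(n+s-p(n-k)\bigr)\ell+O(n).
\]
Thus $(s-p(n-k))\ell\le O(n)$, and the claim follows because $\ell=\omega(1)$.
\end{proof}

\paragraph{Adding up the savings.}
We have $E_{k+s}-E_k=I(y_n;y_{k+1},\dots,y_{k+s}\mid W_k)$. Apply Fact~\ref{fact:variational}, with $g=\eps$ on the items that $\tau$ rejects and $g=1$ on the others. Since $y_n$ is rejected with probability at most $\delta$, Claim~\ref{clm:ghosts} gives
\[
E_{k+s}-E_k\ge(1-\eps)p-\delta\ell\ge\frac{s}{n-k}-o(1).
\]
Using this for $k=0,s,\dots,(B-2)s$, we obtain
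\[
\sum_{k=0}^{n-1}E_k\ge nE_0+\sum_{i=0}^{B-2}\bigl(n-(i+1)s\bigr)\bigl(E_{(i+1)s}-E_{is}\bigr)\ge n\ell+\frac nB\sum_{i=0}^{B-2}\frac{B-i-1}{B-i}-o(n).
\]
The last sum is $B-O(\log B)$. Together with \eqref{eq:warm-sum}, this proves Proposition~\ref{prop:list}.

\section{Sliding Windows and Plausible Keys}
\label{sec:window}

The warm-up relies on each stored item being worth many more bits than its share of the redundancy. This fails for small values and for constant $\eps$. We now develop tools that use a long workload instead.

Throughout the section, fix a dynamic Bloomier filter that uses $M$ bits, and assume that
\begin{equation}
U\le2^{n^{1/3}},\qquad n/U=o(\eps),\qquad\delta\cdot\bigl(b+\log(2/\eps)\bigr)=o(1).
\label{eq:assumptions}
\end{equation}
The first condition only serves to absorb rounding errors. Let $K=\omega(1)$ be any parameter with $K\le\min\{U/n,1/\delta\}$, and set
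\[
B=\lceil\ln K\rceil,\qquad w=\lfloor n/B\rfloor,\qquad T=(B^4+3)n.
\]
Then $B=\omega(1)$, $B=O(n^{1/3})$, and $T/U=O(B^4/K)$. Every fixed power of $B$ is $o(K)$. All error terms below are uniform in the indices.

\subsection{The Hard Distribution}

Let $x_1,\dots,x_T$ be a uniformly random sequence of distinct keys, and let $v_1,\dots,v_T$ be independent uniformly random values. Step $t$ deletes $x_{t-n}$ (if $t>n$) and then inserts $x_t$ with value $v_t$. Thus $x_j$ is present after step $t$ exactly when $j\le t<j+n$.

Let $\sigma_t$ be the configuration after step $t$, and let $Q_t(z)$ be the answer to $\textsc{Query}(z)$ on $\sigma_t$. The false-positive guarantee gives
\begin{equation}
\E\mu(\{z:Q_t(z)\ne\bot\})\le\eps+n/U=(1+o(1))\eps.
\label{eq:accepted}
\end{equation}
Let $\cH_j=(R,x_1,v_1,\dots,x_j,v_j)$ be the \defn{history} up to step $j$, which determines $\sigma_1,\dots,\sigma_j$. For $j\le t<j+n$, define
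\[
D_{j,t}=\ln U-H(x_j\mid\cH_{j-1},\sigma_t)\in[0,\ln U].
\]

We will look at $B$ evenly spaced keys at a random time. Independently of everything else, choose $t_0$ uniformly from $\{2n+1,\dots,T-n\}$ and $d$ uniformly from $\{0,\dots,w-1\}$. For $0\le k\le B$, put
\[
t_k=t_0-kw,\qquad j_k=t_k-d,
\]
so that larger indices refer to the more distant past. For $u\in[B]$, the \defn{$u$-th test key} is $x^{(u)}=x_{j_{u-1}}$. It is present at time $t_0$, because $t_0-j_{u-1}<Bw\le n$. Let $D_u$ be the average of $D_{j_{u-1},t_0}$ over $t_0$ and $d$, and let $\bar D=\frac1B\sum_{u=1}^BD_u$.

\begin{lemma}
\label{lem:chain}
We have $M\ln2\ge n\,(b\ln2+\bar D-o(1))$.
\end{lemma}

\begin{proof}
Fix $t\ge n$. By Fact~\ref{fact:source} and the chain rule,
\[
M\ln2\ge H(\sigma_t\mid\cH_{t-n})\ge\sum_{j=t-n+1}^tI(x_j,v_j;\sigma_t\mid\cH_{j-1}).
\]
We have $H(x_j,v_j\mid\cH_{j-1})\ge\ln(U-T)+b\ln2$. Also, $v_j=Q_t(x_j)$ with probability at least $1-\delta$, so Fact~\ref{fact:fano} gives $H(v_j\mid R,\sigma_t,x_j)\le\delta b\ln2+h_2(\delta)=o(1)$. The $j$-th summand is thus at least $b\ln2+D_{j,t}-o(1)$.

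For fixed $t_0$, the indices $j_{u-1}$ are distinct as $(u,d)$ varies. Averaging over $t=t_0$ therefore gives $M\ln2\ge nb\ln2+wB\bar D-o(n)$. Finally, $(n-wB)\bar D\le B\ln U=o(n)$.
\end{proof}

\subsection{Plausible Keys}

For $j\le t<j+n$, let $\Lambda_{j,t}(z)=U\cdot\Pr[x_j=z\mid\cH_{j-1},\sigma_t]$. The set of keys that are \defn{plausible} for position $j$ at time $t$ is
\[
P_{j,t}=\left\{z\in[U]:Q_t(z)\ne\bot\ \text{ and }\ \Lambda_{j,t}(z)\ge\frac1{\eps B^2}\right\}.
\]
This set is determined by $(\cH_{j-1},\sigma_t)$.

To bound $D_{j,t}$ from below, we will guess a function $g$ that approximates $\Lambda_{j,t}$. The next lemma says that we have to pay for the guess only on plausible keys.

\begin{lemma}
\label{lem:test}
Let $g:[U]\to(0,K/\eps]$ be determined by $(\cH_{j-1},\sigma_t)$. Then
\[
D_{j,t}\ge1+\E[\ln g(x_j)]-\E\Bigl[\frac1U\sum_{z\in P_{j,t}}g(z)\Bigr]-o(1).
\]
\end{lemma}

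\begin{proof}
Writing $\Lambda=\Lambda_{j,t}$, we have
\[
1+\E[\ln g(x_j)]-D_{j,t}=\E\Bigl[\frac1U\sum_{z\in[U]}\Lambda(z)\ln\frac{e\,g(z)}{\Lambda(z)}\Bigr].
\]
For $z\in P_{j,t}$, the summand is at most $g(z)$, by \eqref{eq:elementary}. For any other $z$, it is at most $\phi(\Lambda(z))$, where $\phi(y)=y\ln\frac{eK}{\eps y}$. The function $\phi$ is concave, vanishes at $0$, and increases on $[0,K/\eps]$. By \eqref{eq:accepted}, the keys that are accepted but not plausible contribute at most
\[
2\eps\cdot\phi\bigl(1/(\eps B^2)\bigr)=2B^{-2}\ln(eKB^2)=O(1/B).
\]
For the keys that are not accepted, note that the average of $\Lambda(z)\ind[Q_t(z)=\bot]$ has expectation $\Pr[Q_t(x_j)=\bot]\le\delta$. By Jensen's inequality, they contribute at most $\phi(\delta)$. This is $o(1)$, by \eqref{eq:assumptions} and $K\le1/\delta$.
\end{proof}

Next, we show that a key that is plausible for position $j$ almost always keeps its answer for as long as $x_j$ is present.

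\begin{lemma}
\label{lem:persist}
Let $n\le t\le T-n$. There are numbers $\xi_{j,t}\ge0$, for $t-n<j\le t$, with $\sum_j\xi_{j,t}\le2nT/U$, such that for all $t\le t'<j+n$,
\[
\E\mu\bigl(\{z\in P_{j,t}:Q_{t'}(z)\ne Q_t(z)\}\bigr)\le\eps B^2(2\xi_{j,t}+3\delta).
\]
\end{lemma}

\begin{proof}
Let $Y=(x_i,v_i)_{t<i\le t+n}$ be the next $n$ insertions, and let $\xi_{j,t}=I(x_j;Y\mid\cH_{j-1},\sigma_t)$. By the chain rule, and because $\cH_t$ determines $\sigma_t$,
\[
\sum_j\xi_{j,t}\le H(Y\mid\cH_{t-n},\sigma_t)-H(Y\mid\cH_t)\le n\ln\frac U{U-T}\le\frac{2nT}U.
\]
Steps $t+1,\dots,t'$ delete only keys with index at most $t'-n<j$. So the set $Z=\{z:Q_{t'}(z)\ne Q_t(z)\}$ is determined by $(\cH_{j-1},\sigma_t,Y)$. Since $x_j$ is present at both times, $\Pr[x_j\in Z]\le2\delta$.

Let $\tilde x$ be a conditionally independent copy of $x_j$ given $(\cH_{j-1},\sigma_t)$. Fact~\ref{fact:variational}, with $g=1/2$ on $Z$ and $g=1$ elsewhere, gives $\xi_{j,t}\ge\frac12\Pr[\tilde x\in Z]-2\delta\ln2$. Hence
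\[
2\xi_{j,t}+3\delta\ge\Pr[\tilde x\in Z]=\E\Bigl[\frac1U\sum_{z\in Z}\Lambda_{j,t}(z)\Bigr]\ge\frac{\E\mu(P_{j,t}\cap Z)}{\eps B^2}.\qedhere
\]
\end{proof}

\subsection{Windows}

From now on, expectations also range over $t_0$ and $d$. For $0\le l\le m\le B$, define
\[
A(l,m)=\bigcup_{l\le k\le i<m}P_{j_i,t_k},\qquad a_m=\E\mu(A(0,m)).
\]
In words, $A(l,m)$ consists of the keys that were made plausible by the window between times $t_m$ and $t_l$. The sets grow with the window, so $0=a_0\le a_1\le\dots\le a_B$. We also define
\[
P^{(u)}=P_{j_{u-1},t_0},\qquad\Bad=\bigcup_{0\le k\le i<B}\{z\in P_{j_i,t_k}:Q_{t_0}(z)\ne Q_{t_k}(z)\}.
\]
Note that $t_u<j_{u-1}$. Thus, once $t_0$ and $d$ are fixed, the sets $A(u,m)$ and the answers $Q_{t_k}$ for $k\ge u$ are determined by the history before the $u$-th test key. We may therefore use them when we apply Lemma~\ref{lem:test} to that key.

\begin{lemma}
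\label{lem:windows}
Let $u\in[B]$ and $0\le r\le B-u$. Then:
\begin{enumerate}
\item[(a)] $\E\mu(\Bad)=O(\eps B^8/K)$, and $a_B\le(1+o(1))\eps$;
\item[(b)] $\Pr[x^{(u)}\in A(u,u+r)]=a_r\pm O(B^{-3})$;
\item[(c)] $\E\mu\bigl(P^{(u)}\setminus A(u,u+r)\bigr)\le a_{u+r}-a_r+2\eps B^{-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply Lemma~\ref{lem:persist} with $(j,t,t')=(j_i,t_k,t_0)$. For fixed $t_0$ and $k$, the indices $j_i$ are distinct as $(i,d)$ varies. So $\sum_{i=k}^{B-1}\E_d[\xi_{j_i,t_k}]\le2nT/(wU)=O(B^5/K)$. Summing over $k$ and using $\delta\le1/K$ gives the bound on $\Bad$. Every key of $A(0,B)\setminus\Bad$ is accepted at time $t_0$, so \eqref{eq:accepted} gives the bound on $a_B$.

For the other parts, observe that $A(u,u+r)$ is what $A(0,r)$ would be if $t_0$ were replaced by $t_0-uw$. This shift changes the law of $t_0$ by at most $B^{-4}$ in total variation. For any fixed choice of the times, the set lies in the union of $B$ accepted sets, so its expected measure is at most $2B\eps$. Hence
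\[
|\E\mu(A(u,u+r))-a_r|\le2\eps B^{-3}.
\]
Part (b) follows because, given the history before it, $x^{(u)}$ is within total variation distance $T/U$ of uniform. Part (c) follows because $P^{(u)}$ and $A(u,u+r)$ both lie in $A(0,u+r)$.
\end{proof}

\section{Lower Bound for Dynamic Retrieval and Bloomier Filters}
\label{sec:main}

We can now prove our main result.

\begin{theorem}
\label{thm:main}
Assume \eqref{eq:assumptions}, and assume that $b\ge1$ or $\eps=o(1)$. Let $K=\min\{U/n,1/\delta\}$. The optimal space of a dynamic Bloomier filter is
\[
nb+n\cdot\min_{0<\lambda\le\eps}\left\{\log\frac e\lambda+\frac\lambda2\,(1-2^{-b})\log K\right\}\pm o(n)
\]
bits. In particular, the optimal space of error-free dynamic retrieval is given by \eqref{eq:retrieval}.
\end{theorem}

This section proves the lower bound, and Appendix~\ref{sec:upper-main} proves the upper bound. Define
\begin{equation}
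L=(1-2^{-b})\ln K,\qquad\lambda=\min\{\eps,2/L\},\qquad\rho=\lambda L/2\in[0,1],
\label{eq:parameters}
\end{equation}
with $\lambda=\eps$ if $L=0$. This $\lambda$ attains the minimum in the theorem. By Lemma~\ref{lem:chain}, it suffices to show that
\begin{equation}
\bar D\ge\ln(e/\lambda)+\rho-o(1).
\label{eq:goal}
\end{equation}
If $b=0$, the bound does not depend on $K$, and we run Section~\ref{sec:window} with $\min\{K,1/\eps\}$ in place of $K$. In all cases, we then have
\begin{equation}
\lambda B=O(1)\qquad\text{and}\qquad\eps/\lambda\le B.
\label{eq:scales}
\end{equation}

\paragraph{Intuition.}
Suppose for a moment that $a_u=\gamma u/B$, as for fingerprints from a range of size $n/\gamma$. Consider a key of age $xn$. It lies in a set of measure $\gamma x$, which accounts for $\ln\frac1{\gamma x}$ nats. With probability $\gamma(1-x)$, it had already been made plausible by an older key that is still present. Its value then disagrees with the existing answer with probability $1-2^{-b}$. By Lemma~\ref{lem:persist}, very few such keys ever change their answer, so a disagreement accounts for another $\ln K$ nats. Integrating over $x\in[0,1]$ gives $\ln(e/\gamma)+\gamma L/2$.

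The data structure is, of course, free to choose a nonlinear sequence $a_u$. We first bound $D_u$ for an arbitrary sequence, and then show that nothing is gained.

\paragraph{Definitions.}
For $1\le u\le B-1$, let
\[
\nu_u=\min_{u\le m\le B-1}(a_m-a_{m-u}),\qquad\text{and let}\qquad\bar a=\frac1B\sum_{r=0}^{B-1}a_r.
\]
Fix a constant $\theta\in[1/2,1)$, which will eventually tend to $1$.

\begin{lemma}
\label{lem:one-key}
For $1\le u\le B-1$,
\[
D_u\ge1+\ln\frac{\theta B}{\lambda u}-\frac{\theta B}\lambda\cdot\frac{\nu_u}u+(L-11\ln B)\,a_{B-u}-\frac{a_u}{\lambda B}-o(1).
\]
\end{lemma}

\begin{proof}
Write $x=x^{(u)}$ and $A=A(u,B)$. For each $z\in A$, take the first pair $(i,k)$, in some fixed order, with $u\le k\le i<B$ and $z\in P_{j_i,t_k}$. Call $c(z)=Q_{t_k}(z)\in[2^b]$ the \emph{committed value} of $z$. Let
\[
C=\{z\in A:Q_{t_0}(z)\ne c(z)\}\subseteq\Bad.
\]
The value inserted with $x$ is uniform and independent of $(x,A,c)$. If $x\in A$, this value differs from $c(x)$, and $x$ is answered correctly at time $t_0$, then $x\in C$. Hence
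\begin{equation}
\Pr[x\in C]\ge(1-2^{-b})\Pr[x\in A]-\delta.
\label{eq:collision}
\end{equation}
Let $g_1=\theta B/(\lambda u)$ and $g_0=1/(\lambda B)$. We apply Lemma~\ref{lem:test}, for each $t_0$ and $d$, with
\[
g(z)=\begin{cases}g_1&\text{if }z\notin A,\\g_0&\text{if }z\in A\setminus C,\\g_0K/B^9&\text{if }z\in C.\end{cases}
\]
By \eqref{eq:scales}, we have $g_0\le1/\eps$ and $g_1\le B^2g_0$, so $g\le K/\eps$ as required. By \eqref{eq:collision} and Lemma~\ref{lem:windows}(b),
\begin{align*}
\E[\ln g(x)]&=\ln g_1-\Pr[x\in A]\ln\frac{g_1}{g_0}+\Pr[x\in C]\ln\frac K{B^9}\\
&\ge\ln g_1+(L-11\ln B)\Pr[x\in A]-\delta\ln K\\
&\ge\ln g_1+(L-11\ln B)\,a_{B-u}-o(1).
\end{align*}
The set $A$ contains $A(u,u+r)$ for every $r\le B-u$, so Lemma~\ref{lem:windows}(c) gives $\E\mu(P^{(u)}\setminus A)\le\nu_u+2\eps B^{-3}$. Also, $P^{(u)}\subseteq A(0,u)$ and $C\subseteq\Bad$. Using Lemma~\ref{lem:windows}(a),
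\[
\E\Bigl[\frac1U\sum_{z\in P^{(u)}}g(z)\Bigr]\le g_1(\nu_u+2\eps B^{-3})+g_0a_u+\frac{g_0K}{B^9}\E\mu(\Bad)\le g_1\nu_u+g_0a_u+O(1/B).
\]
Substituting both estimates into Lemma~\ref{lem:test} completes the proof.
\end{proof}

The next inequality is what singles out the linear sequence, for which it is an equality.

\begin{lemma}
\label{lem:averaging}
We have $\displaystyle\sum_{u=1}^{B-1}\frac{\nu_u}u\le\min\{2\bar a,\ a_{B-1}\}$.
\end{lemma}

\begin{proof}
Let $\bar a_m=\frac1{m+1}\sum_{r=0}^ma_r$, so that $\bar a_0=0$ and $\bar a_{B-1}=\bar a$. Since $\frac1u-\frac1B=\sum_{m=u}^{B-1}\frac1{m(m+1)}$,
\[
\sum_{u=1}^{B-1}\Bigl(\frac1u-\frac1B\Bigr)\nu_u\le\sum_{m=1}^{B-1}\frac1{m(m+1)}\sum_{u=1}^m(a_m-a_{m-u})=\sum_{m=1}^{B-1}(\bar a_m-\bar a_{m-1})=\bar a.
\]
It remains to add $\frac1B\sum_u\nu_u$. This is at most $\bar a$, because $\nu_u\le a_u$. It is also at most $a_{B-1}-\bar a$, because $\nu_u\le a_{B-1}-a_{B-1-u}$.
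\end{proof}

\paragraph{Completing the proof.}
For the last test key, we apply Lemma~\ref{lem:test} with the constant function $g=1/\eps$. By \eqref{eq:accepted} and \eqref{eq:scales}, this gives $D_B\ge\ln(1/\lambda)-O(\ln B)$. We average this bound with those of Lemma~\ref{lem:one-key}, using Lemma~\ref{lem:averaging} and the estimate $\frac1B\sum_{u<B}\ln(B/u)=1-o(1)$. Writing $y=\bar a/\lambda$, we get
\begin{equation}
\bar D\ge\ln\frac{e^2\theta}\lambda-\theta\min\Bigl\{2y,\frac{a_B}\lambda\Bigr\}+(2\rho-\zeta)\,y-o(1),
\label{eq:average}
\end{equation}
where $\zeta=11\lambda\ln B+1/B$, which is $o(1)$ by \eqref{eq:scales}.

\paragraph{Case 1: $\rho=1$.}
Bound the minimum by $2y$. The terms in $y$ then add up to $(2-2\theta-\zeta)y\ge0$, so $\bar D\ge\ln(e/\lambda)+1+\ln\theta-o(1)$.

\paragraph{Case 2: $\rho<1$.}
Now $\lambda=\eps$, so $y\le a_B/\lambda\le1+o(1)$ by Lemma~\ref{lem:windows}(a). A minimum is at most any weighted average, so the minimum in \eqref{eq:average} is at most $2\rho y+(1-\rho)+o(1)$. Thus $\bar D\ge\ln(e/\lambda)+\rho+\ln\theta-o(1)$.

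\medskip
Since $\theta$ can be taken arbitrarily close to $1$, both cases give \eqref{eq:goal}. This proves the lower bound in Theorem~\ref{thm:main}.

\section{Lower Bound for Constant False-Positive Rates}
\label{sec:constant}

\begin{theorem}
\label{thm:constant}
Fix $\eps\in(0,1)$, let $\lambda=\ln\frac1{1-\eps}$, and define
\[
\beta(\eps)=\begin{cases}\log(e/\lambda)&\text{if }\lambda\le1,\\(1-\eps)\,e\log e&\text{if }\lambda>1.\end{cases}
\]
If $U=\omega(n)$ and $\delta=o(1)$, then every dynamic filter uses at least $\beta(\eps)n-o(n)$ bits. Conversely, there is a dynamic filter with $\delta=0$ that uses at most $1.13\,\beta(\eps)n$ bits and, if $\lambda\le1$, one that uses at most $(\beta(\eps)+\lambda/2)n+o(n)$ bits.
\end{theorem}

The upper bounds are proven in Appendix~\ref{sec:upper-constant}. For the lower bound, we may shrink the universe so that $U\le n^2$, and then Section~\ref{sec:window} applies. Since $K$ may grow arbitrarily slowly, any $\omega(n)$ operations suffice.

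\paragraph{Intuition.}
When $\eps$ is constant, a constant fraction of the keys are already plausible when they arrive, and we can no longer afford to give up on them. We therefore grade each key by how far back one must look to find a window that made it plausible. The further back this is, the more surprising it is for the key to become plausible again. We choose the grades so that every increment of the sequence $a_u$ has the same price. The resulting bound then depends only on $a_B$.

\paragraph{Choosing the weights.}
Let $\kappa=\min\{\lambda,1\}$ and $c=\kappa e^{-\kappa}$. Let $\psi:[0,1]\to[0,\kappa]$ be the increasing function defined by $\psi(x)e^{-\psi(x)}=cx$. Its inverse is $q\mapsto qe^{-q}/c$, so exchanging the order of integration gives
\begin{equation}
\int_0^x\ln\frac{\psi(x)}{\psi(y)}\,dy=\int_0^{\psi(x)}\frac{qe^{-q}}c\cdot\frac{dq}q=\frac{1-e^{-\psi(x)}}c=\frac1c-\frac x{\psi(x)}.
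\label{eq:psi}
\end{equation}
Set $G_i=1/\psi(i/B)$ for $i\in[B]$, and $G_{B+1}=0$. This sequence is decreasing, and $G_1\le B/c\le K/\eps$.

\paragraph{The bound for one key.}
Fix $u\in[B]$. For $z\in[U]$, let $r(z)$ be the largest $r\in\{0,\dots,B-u\}$ with $z\notin A(u,u+r)$, and let $g(z)=G_{B-r(z)}$. The sets $A(u,u+r)$ are nested, so
\begin{align*}
g(z)&=\sum_{r=0}^{B-u}(G_{B-r}-G_{B-r+1})\,\ind[z\notin A(u,u+r)],\\
\ln g(z)&=\ln G_u-\sum_{r=1}^{B-u}\ln\frac{G_{B-r}}{G_{B-r+1}}\,\ind[z\in A(u,u+r)].
\end{align*}
Apply Lemma~\ref{lem:test} and parts (b) and (c) of Lemma~\ref{lem:windows}. The $O(B^{-3})$ errors have total weight $O(B)$, so
\begin{equation}
D_u\ge1+\ln G_u-\sum_{r=1}^{B-u}a_r\ln\frac{G_{B-r}}{G_{B-r+1}}-\sum_{r=0}^{B-u}(G_{B-r}-G_{B-r+1})(a_{u+r}-a_r)-o(1).
\label{eq:graded}
\end{equation}

\paragraph{Summing over the keys.}
Sum \eqref{eq:graded} over $u$, and express the result in terms of the increments $a_k-a_{k-1}\ge0$. Fix $k\in[B]$ and let $m=B-k+1$.

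In the first sum, the $k$-th increment appears whenever $r\ge k$, and each such $r$ occurs for $B-r$ values of $u$. Its coefficient is
\[
\sum_{i=1}^{m-1}i\ln\frac{G_i}{G_{i+1}}=\sum_{i=1}^m\ln\frac{G_i}{G_m}.
\]
In the second sum, it appears whenever $r<k\le u+r\le B$. Each $r<k$ occurs for exactly $m$ values of $u$, so the coefficient telescopes to $mG_m$. With $x=m/B$, the monotonicity of $\psi$ and \eqref{eq:psi} give
\[
\frac1B\Bigl(mG_m+\sum_{i=1}^m\ln\frac{G_i}{G_m}\Bigr)\le\frac x{\psi(x)}+\int_0^x\ln\frac{\psi(x)}{\psi(y)}\,dy=\frac1c.
\]
The increments add up to $a_B\le\eps+o(1)$. Moreover, by \eqref{eq:psi} at $x=1$, the Riemann sum $\frac1B\sum_u\ln G_u$ converges to $\ln(1/\kappa)+(1-e^{-\kappa})/c$. Therefore
\[
\bar D\ge1+\ln\frac1\kappa+\frac{1-e^{-\kappa}-\eps}c-o(1).
\]
The right-hand side is $\ln(e/\lambda)-o(1)$ if $\kappa=\lambda$, and $e(1-\eps)-o(1)$ if $\kappa=1$. By Lemma~\ref{lem:chain}, this proves the lower bound in Theorem~\ref{thm:constant}.

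\appendix

\section{Upper Bounds}
\label{sec:upper}

\subsection{Retrieval and Bloomier Filters}
\label{sec:upper-main}

We prove the upper bound in Theorem~\ref{thm:main}. Let $K=\min\{U/n,1/\delta\}$, and let $\lambda=o(1)$ be as in \eqref{eq:parameters}.

\paragraph{Intuition.}
The lower bound charges for a collision only if the two values differ, and only while both keys are present. To match it, we forget the identity of a colliding key as soon as either condition fails. Random masks make any two values agree with probability $2^{-b}$.

\paragraph{Labels.}
Let $m=\lceil n/\lambda\rceil$. The tape assigns to each key $x$ a \emph{label}, which consists of a \emph{cell} in $[m]$ and a \emph{tag} in $[\lceil K\rceil]$. If $K=U/n$, the labels are given by a uniformly random injection. Otherwise, they are independent and uniform. In both cases, two given keys share a cell with probability at most $1/m$, and three do so with probability at most $1/m^2$. The tape also assigns to $x$ an independent uniform $b$-bit mask, which is XORed onto its value at insertion and removed again by queries.

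We associate a stack of masked values with each label. An insertion pushes onto the stack of its key's label, a deletion pops from it, and a query reads its top. Call $x\in S$ \emph{clean} if no other key with its label was present when $x$ was last inserted, and none is present now. In that case, the entry of $x$ was pushed onto an empty stack, the stack has not been empty since, and it now has height one. So $x$ is answered correctly.

With an injection, all keys are clean. Otherwise, a given key fails to be clean with probability at most $2n/(mK)\le1/K=\delta$.

\paragraph{The data structure.}
Each cell stores a counter $k$, a \emph{default value} $c$ (if $k>0$), and an ordered list of \emph{exceptions}, each of which is a tag with a masked value. We maintain the following invariant. The stack of each label in the cell consists, from the bottom up, of some number of copies of $c$, followed by the exceptions with that tag in list order. The total number of these copies of $c$, over all labels in the cell, is $k$.
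\begin{itemize}
\item An insertion appends an exception to the list.
\item A deletion removes the last exception with the key's tag. If there is none, it decrements $k$.
\item A query returns $\bot$ if the cell is empty. Otherwise, it uses the last exception with the key's tag, or $c$ if there is none.
\end{itemize}
After each insertion or deletion, we tidy the cell. As long as the list is nonempty, and either $k=0$ or the first exception has value $c$, we remove that exception, set $c$ to its value, and increment $k$. All of these steps preserve the invariant.

\paragraph{Correctness.}
By the invariant, a query to a key in $S$ reads the top of its stack, so it is correct with probability at least $1-\delta$. A key outside of $S$ is accepted only if its cell is nonempty, which has probability at most $n/m\le\eps$.

\paragraph{Space.}
We first write down the number of keys in each cell, using $\lceil\log\binom{m+n}n\rceil\le n\log(e/\lambda)+o(n)$ bits. For each cell with at least two keys, we write $k$ in unary, which takes $O(\lambda n)=o(n)$ bits in expectation. There are at most $n$ default values and exception values in total, and they take at most $nb$ bits. Finally, each exception needs a tag of at most $\log K+2$ bits. This encoding is prefix-free.

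If $b=0$, there are no exceptions. Suppose that $b\ge1$, so that $\lambda\log K=O(1)$. A cell with one key has no exception, and a cell with two keys has one only if its two stored values differ. We can therefore charge each exception to a pair of keys with the same cell and different masked values, to a key that is not clean, or to a key in a cell with at least three keys. The expected number of exceptions is thus at most
\[
\frac{\lambda n}2(1-2^{-b})+\frac nK+\lambda^2n.
\]
The tags take $\frac{\lambda n}2(1-2^{-b})\log K+o(n)$ bits in expectation, which completes the proof of Theorem~\ref{thm:main}.

\subsection{Constant False-Positive Rates}
\label{sec:upper-constant}

We prove the upper bounds in Theorem~\ref{thm:constant}, using an entropy-coded multiset of fingerprints (compare \cite{CFG78,BHK26}). Let $\lambda=\ln\frac1{1-\eps}$, fix any $0<\kappa\le\min\{\lambda,1\}$, and set
\[
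\pi=(1-\eps)e^\kappa\le1,\qquad m=\lceil\pi n/\kappa\rceil+1.
\]
Using the tape, each key is independently \emph{tracked} with probability $\pi$, in which case it is hashed to a uniformly random cell in $[m]$. The filter stores the number $N_i$ of tracked keys of $S$ in each cell $i$. It rejects a key exactly when that key is tracked and its cell is empty. A key outside of $S$ is rejected with probability at least $\pi(1-\pi/m)^n\ge\pi e^{-\kappa}=1-\eps$.

\paragraph{Space.}
We write down $n'=\sum_iN_i$, and then encode the counts with a Shannon code for the multinomial distribution. This takes at most
\[
\log\frac{m^{n'}\prod_iN_i!}{n'!}+O(\log n)\le n'\log\frac{em}{n'}+\sum_i\binom{N_i}2+O(\log n)
\]
bits. The function $y\mapsto y\log(em/y)$ is concave, and it is increasing on $[0,m]$. Since $\E n'\le\pi n\le m$ and $\E\sum_i\binom{N_i}2\le\pi^2n^2/(2m)$, the expected space is at most
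\[
(1-\eps)e^\kappa\left(\log\frac e\kappa+\frac\kappa2\right)n+o(n).
\]
If $\lambda\le1$, the choice $\kappa=\lambda$ gives $(\beta(\eps)+\lambda/2)n+o(n)$ bits, which is less than $1.08\,\beta(\eps)n$ when $\lambda\le0.4$. If $\lambda>0.4$, the choice $\kappa=0.4$ gives less than $4.423(1-\eps)n$ bits. Since $\ln(e/\lambda)\ge e^{1-\lambda}$ for $\lambda\le1$, we always have $\beta(\eps)\ge(1-\eps)e\log e>3.921(1-\eps)$. The ratio is therefore below $1.13$, which completes the proof of Theorem~\ref{thm:constant}.

\end{document}
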